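\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{goal}{Goal}
\newcommand{\eps}{\epsilon}
\newcommand{\mst}{\mathrm{MST}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\off}{\mathsf{off}}
\newcommand{\spr}{\mathsf{sp}}
\newcommand{\dep}{\mathsf{depth}}

\title{Light Spanners in Minor-Closed Classes: The Four Growth Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphs that exclude a fixed minor have $(1+\eps)$-spanners whose lightness depends only on $\eps$. For planar graphs the optimal lightness is $\Theta(1/\eps)$. For $K_6$-minor-free graphs, Le and Solomon showed that it is $\tilde\Theta(1/\eps^2)$.

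We determine the growth rate for \emph{every} proper minor-closed class. Exactly four rates occur:
\[
\Theta(1),\qquad \tilde\Theta(\eps^{-1}),\qquad \eps^{-1}\cdot 2^{\Theta(\sqrt{\log(1/\eps)})},\qquad \tilde\Theta(\eps^{-2}),
\]
where $\tilde\Theta$ hides factors polylogarithmic in $1/\eps$. Each rate is characterized by explicit families of minors, and the greedy spanner attains all four upper bounds. In particular, no class has an exponent strictly between $1$ and $2$. The third rate is the true lightness of graphs that exclude a large M\"obius ladder. As another consequence, graphs of bounded genus with boundedly many apex vertices have spanners of lightness $\tilde O(1/\eps)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E,w)$ be a connected graph with positive edge weights. A spanning subgraph $S$ is a \emph{$t$-spanner} of $G$ if $d_S(u,v)\le t\cdot d_G(u,v)$ for all $u,v\in V$. Its \emph{lightness} is $w(S)/w(\mst(G))$. Light $(1+\eps)$-spanners are the first step in approximation schemes for the traveling salesman problem \cite{Klein05,BLW17}, and there the lightness enters the exponent of the running time. Its dependence on $\eps$ has been studied one class at a time.

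\paragraph{Planar and bounded-genus graphs.}
Alth\"ofer et al.\ \cite{ADDJS93} proved that the greedy $(1+\eps)$-spanner of a planar graph has lightness $O(1/\eps)$, which is optimal. Grigni \cite{Grigni00} extended the linear bound to every fixed genus.

\paragraph{Minor-free graphs.}
For $n$-vertex graphs with a fixed excluded minor, Grigni and Sissokho \cite{GS02} obtained lightness $O(\eps^{-1}\log n)$. The dependence on $n$ was removed by Grigni and Hung \cite{GH12} for bounded pathwidth, and in general by Borradaile, Le and Wulff-Nilsen \cite{BLW17}, whose bound is $\tilde O(\eps^{-3})$. Le and Solomon \cite{LS21} improved this to $\tilde O(r/\eps+1/\eps^2)$ for $K_r$-minor-free graphs. They also constructed graphs of treewidth at most $4$ that require lightness $\Omega(1/\eps^2)$, so their bound is tight for $r\ge6$ up to logarithmic factors. Larger stretch is treated by Bodwin, Hoppenworth and Tan \cite{BHT25}.

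\subsection{Research Agenda: From Excluded Cliques to All Classes}

These results leave a gap of a factor $1/\eps$ for a general minor-closed class. They do not say what separates the linear classes from the quadratic ones, or whether anything lies in between.

For a class $\mc$, let $\Lambda_\mc(\eps)$ be the supremum, over all connected graphs in $\mc$ and all positive weightings, of the least lightness of a $(1+\eps)$-spanner.

\begin{goal}\label{goal}
Find the growth rate of $\Lambda_\mc(\eps)$ for every proper minor-closed class $\mc$, and identify the minors responsible for it.
\end{goal}

Throughout, $0<\eps\le1/2$, logarithms are to base $2$, and $\mc$ contains $K_2$. Implicit constants may depend on $\mc$ and on nothing else.

\subsection{Our Contribution}

We achieve Goal~\ref{goal} by means of three obstructions. The first is a large \emph{bond}, that is, the set of edges between the two parts of a partition of a connected graph into two connected parts. The other two are recursive.

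\begin{definition}[Tower]
A \emph{gadget} is a graph with two terminals and a set of \emph{rail edges}. Let $\mf$ be a family of gadgets. A \emph{tower of height $0$} over $\mf$ is a single edge, whose ends are its terminals. A \emph{tower of height $h+1$} is obtained from a gadget in $\mf$ by replacing each rail edge by a tower of height $h$, whose terminals are identified with the ends of that edge in either order. Different edges may receive different towers. The terminals of the result are those of the gadget.
\end{definition}

\begin{definition}[Ladder]
For $k\ge3$, the \emph{$k$-ladder} consists of a path $v_0v_1\cdots v_{2k+1}$ of rail edges and the \emph{rungs} $v_iv_{i+k}$ for $1\le i\le k$. Its terminals are $v_0$ and $v_{2k+1}$.
\end{definition}

\begin{definition}[Weave]
Let $Y$ be a tree and $k\ge2$. A sequence of vertices of $Y$ is \emph{$(0,k)$-woven} if it has length one. It is \emph{$(j,k)$-woven} if it is a concatenation of $2k$ sequences that are $(j-1,k)$-woven, and some edge of $Y$ separates the odd-numbered sequences from the even-numbered ones.

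For $j\ge1$ and $n=(2k)^j$, a \emph{$(j,k)$-weave} consists of a tree $Y$, a path $x_0x_1\cdots x_n$ of rail edges disjoint from $Y$, and \emph{rungs} $x_iy_i$ for $1\le i\le n$, where $y_1,\dots,y_n$ is $(j,k)$-woven in $Y$. Its terminals are $x_0$ and an arbitrary vertex of $Y$.
\end{definition}

We say that $\mc$ \emph{has ladder towers} if, for all $k,h$, it contains the tower of height $h$ over the $k$-ladder. It \emph{has weave towers} if, for all $j,k,h$, it contains some tower of height $h$ over the family of $(j,k)$-weaves.

\begin{theorem}[Classification]\label{thm:main}
Every proper minor-closed class $\mc$ satisfies exactly one of the following.
\begin{enumerate}[label=(\Roman*),noitemsep]
\item Bonds in $\mc$ have bounded size, and $\Lambda_\mc(\eps)=\Theta(1)$.
\item Bonds in $\mc$ have unbounded size, $\mc$ has neither weave towers nor ladder towers, and $\Omega(\eps^{-1})\le\Lambda_\mc(\eps)\le O(\eps^{-1}\log^{O(1)}(1/\eps))$.
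\item $\mc$ has weave towers but not ladder towers, and $\Lambda_\mc(\eps)=\eps^{-1}\cdot2^{\Theta(\sqrt{\log(1/\eps)})}$ as $\eps\to0$.
\item $\mc$ has ladder towers, and $\Omega(\eps^{-2})\le\Lambda_\mc(\eps)\le O(\eps^{-2}\log(1/\eps))$.
\end{enumerate}
All the upper bounds hold for the greedy spanner.
\end{theorem}

Ladder towers are, up to small changes, the lower-bound graphs of Le and Solomon \cite{LS21}, and the bounds on $\Lambda_\mc$ in (IV) are theirs. Theorem~\ref{thm:main} shows that their construction is the \emph{only} cause of a polynomially superlinear dependence on $1/\eps$. For instance, $H$-minor-free graphs have lightness at most $\eps^{-1-o(1)}$ if $H$ is a minor of some ladder tower, and lightness $\tilde\Theta(\eps^{-2})$ for every other $H$.

\paragraph{An intermediate rate.}
Case (III) occurs for a single familiar excluded minor. The \emph{M\"obius ladder} $M_m$ is a cycle of length $2m$ together with the $m$ edges joining opposite vertices.

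\begin{theorem}\label{thm:mobius}
For every fixed $m\ge37$, the class $\mc$ of $M_m$-minor-free graphs has $\Lambda_\mc(\eps)=\eps^{-1}\cdot2^{\Theta(\sqrt{\log(1/\eps)})}$.
\end{theorem}

\paragraph{Apices.}
The classification also reduces upper bounds for specific classes to checking a minor condition. For the following classes, the best earlier bound we know of is the general $\tilde O(\eps^{-2})$ bound of \cite{LS21}.

\begin{corollary}\label{cor:apex}
Fix $a$. Graphs that do not contain $a$ vertex-disjoint non-planar subgraphs have $(1+\eps)$-spanners of lightness $\tilde O(1/\eps)$. This includes graphs that have bounded genus after the deletion of boundedly many vertices.
\end{corollary}

We do not determine the logarithmic factors in (II) and (IV) or the constant in the exponent in (III). We also do not improve the bound of \cite{LS21} for excluded cliques.

\subsection{A Framework with Ranks}

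The main work is in the following theorem.

\begin{theorem}\label{thm:framework}
Let $\mc$ be a proper minor-closed class. The greedy $(1+\eps)$-spanner of a weighted graph in $\mc$ has lightness $O(\Gamma\eps^{-1}\log(1/\eps))$, where one may take
\begin{enumerate}[label=(\alph*),noitemsep]
\item $\Gamma=1/\eps$ in all cases;
\item $\Gamma=2^{O(\sqrt{\log(1/\eps)})}$ if $\mc$ does not have ladder towers;
\item $\Gamma=\log^{O(1)}(1/\eps)$ if $\mc$ has neither ladder towers nor weave towers.
\end{enumerate}
\end{theorem}

As in Chechik and Wulff-Nilsen \cite{CW16} and in \cite{BLW17,LS21}, we process well-separated weight scales, maintain a tree of clusters, and pay for edges with the decrease of a potential. In \cite{LS21} the potential measures length. The difficult configuration is an almost straight path of length $L$ with $1/\eps$ chords, since all these chords together may shorten it by only $\eps L$.

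We add a second source of payment. Each cluster has a \emph{rank}, which records the height of a tower inside it, and length of higher rank has lower potential. Ranks are bounded when tall towers are excluded. If the chords on a path assemble its towers into a taller one, then the rank of the whole path increases, and this pays for all the chords. Otherwise the order in which the chords occur is restricted. We bound their number by a multiscale argument about sequences in trees, and weaves arise as the extremal configurations of that argument. The graph minor structure theorem is not used.

\subsection{Glossary}

\begin{center}
\begin{tabular}{|l|l|}\hline
\textbf{Notation}&\textbf{Meaning}\\\hline
$S$, $\tilde S$&The greedy spanner, and the same graph with its MST subdivided.\\\hline
$E_i$&The level-$i$ chords; their weights lie in $[L,2L)$.\\\hline
$\tau$, $\delta$&$\tau=\eps L/2$ and $\delta=\tau/100$.\\\hline
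$T$, $\omega$, $d_T$&The cluster tree, its node weights and its distance function.\\\hline
$\Phi$, $\Delta_H$&The potential, and its decrease when the hub $H$ is merged.\\\hline
$\Gamma$&The factor in Theorem~\ref{thm:framework}.\\\hline
\end{tabular}
\end{center}

\section{Preliminaries}

Graphs are finite and simple. The \emph{greedy} $(1+\eps)$-spanner scans the edges by non-decreasing weight and keeps $uv$ when the edges kept so far contain no $u$--$v$ path of length at most $(1+\eps)w(uv)$.

\begin{lemma}[\cite{ADDJS93}]\label{lm:greedy}
The greedy spanner $S$ contains a minimum spanning tree of $G$. Every edge $e=uv$ of $S$ satisfies $d_{S-e}(u,v)>(1+\eps)w(e)$.
\end{lemma}

\begin{lemma}\label{lm:sparse}
For every $r$ there is a constant $c_r$ such that the following hold in every $K_r$-minor-free graph.
\begin{enumerate}[label=(\roman*),noitemsep]
\item The number of edges is at most $c_r$ times the number of vertices \cite{Mader68}.
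\item For every non-empty vertex set $A$, the vertices outside $A$ have at most $c_r|A|$ distinct neighborhoods in $A$ \cite{RSS19}.
\end{enumerate}
\end{lemma}

We also use the Erd\H{o}s--Szekeres theorem \cite{ES35}: a sequence of $a^2$ distinct numbers has a monotone subsequence of length $a$.

A \emph{model} of a graph $Z$ assigns disjoint connected \emph{branch sets} to the vertices of $Z$, so that adjacent vertices receive adjacent sets. In a subdivision of $S$, the vertices of $S$ are called \emph{original}.

\begin{observation}\label{obs:subdiv}
If $Z$ has a model in a subdivision of $S$ in which every branch set contains an original vertex, then $Z$ is a minor of $S$.
\end{observation}
\begin{proof}
Restrict each branch set to its original vertices. It remains connected in $S$. If two branch sets are adjacent along a subdivided edge, then each of them extends to its own end of that edge, so they remain adjacent.
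\end{proof}

\section{Applications}

In this section we derive the results of the introduction from Theorem~\ref{thm:framework} and the following lower bounds, which are proved in Section~\ref{sec:lower}.

\begin{theorem}\label{thm:lower}
Let $\mc$ be minor-closed. Then $\Lambda_\mc(\eps)$ is $\Omega(\eps^{-1})$ if bonds in $\mc$ have unbounded size, $\Omega(\eps^{-1}2^{\sqrt{\log(1/\eps)}})$ if $\mc$ has weave towers, and $\Omega(\eps^{-2})$ if $\mc$ has ladder towers.
\end{theorem}

\subsection{The Classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that bonds have size at most $b$. By Lemma~\ref{lm:greedy}, each edge of $S$ weighs at most as much as the MST path between its ends. The edges whose paths use a given MST edge form a bond of $S$. Hence $w(S)\le b\cdot w(\mst)$. By Theorem~\ref{thm:lower}, such a class has neither kind of tower. The four cases are therefore exclusive and exhaustive. The remaining bounds are Theorems~\ref{thm:framework} and~\ref{thm:lower}.
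\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apex}]
The class is proper and minor-closed. Planar graphs have lightness $O(1/\eps)$ \cite{ADDJS93}, so by Theorem~\ref{thm:lower} they have neither kind of tower. For each kind, fix parameters for which every tower of height $h$ is non-planar. Every gadget has two vertex-disjoint rail edges. A tower of height $h+a$ thus contains $2^a\ge a$ disjoint towers of height $h$, and is not in the class. Now apply Theorem~\ref{thm:framework}(c). The last sentence of the corollary holds because Euler genus is additive over components.
\end{proof}

\subsection{Excluding a M\"obius Ladder}

\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
In the tower of height $2$ over the $m$-ladder, the terminals of the ladder that replaces $v_1v_2$ are joined by a path outside that ladder. This gives an $M_m$ minor, so $\mc$ does not have ladder towers. It remains to construct $M_m$-minor-free weave towers.

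\paragraph{The construction.}
Define a rooted tree with a $(d,k)$-woven sequence by induction on $d$. For $d=0$, take a single vertex. For $d\ge1$, take an edge $\rho\rho'$, with root $\rho$, and $2k$ copies of the construction for $d-1$. Identify their roots alternately with $\rho$ and $\rho'$, and concatenate their sequences. For $d=j$ this defines a $(j,k)$-weave, whose second terminal we take to be the root. Let $Z$ be a tower of height $h\ge1$ over this weave.

We describe a tree decomposition of $Z$. Consider any copy of the construction with $d\ge1$, in any gadget of $Z$. Let its $2k$ subsequences occupy the index intervals $(a_0,a_1],\dots,(a_{2k-1},a_{2k}]$. Its bag is $\{\rho,\rho',z_0,\dots,z_{2k}\}$, where $z_i=x_{a_i}$. If $d\ge2$, its children are the bags of its $2k$ subsequences. If $d=1$, they are the top bags of the towers on its rail edges, when these towers have positive height.

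Adjacent bags share at most three vertices. Order $z_0,\dots,z_{2k}$ cyclically. Each branch of the decomposition at this bag corresponds to its own consecutive pair $z_i,z_{i+1}$, and attaches to the bag only within $\{z_i,z_{i+1},\rho,\rho'\}$. The branch containing the parent corresponds to $z_{2k},z_0$. Edges among the $z_i$ join only consecutive ones.

\paragraph{There is no $M_m$ minor.}
Suppose that $Z$ contains a model of $M_m$, and mark one vertex in each of its $2m$ branch sets. The $m$ opposite pairs of $M_m$ are cyclically ordered. Delete a set $U$ of vertices from $Z$, and call a pair \emph{hit} if $U$ meets one of its two branch sets. A maximal run of hit pairs in which only one branch set is met still connects the pairs on its two sides. So the pairs that are not hit lie in at most $\max\{1,\lfloor|U|/2\rfloor\}$ components of $Z-U$. Therefore some component has at least $2m-6$ marks if $|U|\le3$, and at least $m-5$ marks if $|U|\le5$.

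Direct each edge of the decomposition toward the side containing the component with at least $2m-6$ marks, and take a sink bag. Each branch at this bag has at most $6$ marks outside the bag. Assign to $z_i$ its own mark, if it has one, and the marks outside the bag in the branch of $z_i,z_{i+1}$. This is at most $7$ marks. Split the cyclic order into at most three arcs with at most $2m/3+7$ marks each. Delete $\rho$, $\rho'$ and the first vertex of each arc. Every remaining component has at most $2m/3+7$ marks. Hence $m-5\le2m/3+7$, that is, $m\le36$.

Thus $\mc$ is in case (III) of Theorem~\ref{thm:main}.
\end{proof}

\section{Lightness Lower Bounds}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Since $\Lambda_\mc\ge1$, we may assume that $\eps$ is small. The next lemma abstracts the recursion used in \cite{LS21}.

Consider a weighted gadget with terminals $s,t$ at distance $D$. Call the weighting \emph{$(\gamma,\mu)$-good} if the following hold.
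\begin{enumerate}[label=(\roman*),noitemsep]
\item Each rail edge is a shortest path, and the rail edges weigh at least $(1-\gamma)D$ in total. They are contained in a spanning tree of weight at most $(1+\gamma)D$.
\item The rungs weigh at least $\mu D$ in total.
\item After an edge $st$ of weight $D$ is added, every path between the ends of a rung $e$, other than $e$ itself, is longer than $(1+\eps)w(e)$.
\end{enumerate}

\begin{lemma}\label{lm:recursion}
Let $0<\gamma\le1/2$, and suppose that each gadget in $\mf$ has a $(\gamma,\mu)$-good weighting. Then every tower of height $h=\lceil1/\gamma\rceil$ over $\mf$ can be weighted so that all its $(1+\eps)$-spanners have lightness $\Omega(\mu/\gamma)$.
\end{lemma}
\begin{proof}
Scale the top gadget to have terminal distance $1$. Scale every other gadget so that its terminal distance is the weight of the rail edge it replaces. By induction from the bottom, each subtower has the same terminal distance as its top gadget. By induction from the top, a path outside a subtower between its terminals is at least as long as that distance. Here we use that rail edges are shortest paths, and remain so when the edge $st$ of (iii) is added. So (iii) forces every rung of every gadget into the spanner.

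The terminal distances of the gadgets at depth $i$ sum to at least $(1-\gamma)^i$. The rungs therefore weigh at least $\mu\sum_{i<h}(1-\gamma)^i=\Omega(\mu/\gamma)$. By (i) and induction, the tower has a spanning tree of weight at most $(1+\gamma)^h=O(1)$.
\end{proof}

\paragraph{Bonds.}
Let $q=\lceil1/\eps\rceil$. A bond with $q^2$ edges has at least $q$ distinct endpoints on one side. Contract the other side to a vertex $z$. Contract a spanning tree of the first side to a tree on $q$ vertices, all adjacent to $z$. Give the tree edges weight $2\eps$ and the edges at $z$ weight $1$. Every $(1+\eps)$-spanner contains all $q$ edges at $z$, while $w(\mst)\le3$.

\paragraph{Ladders.}
Let $k=\lfloor1/\eps\rfloor$. Give the rail edges weight $1$ and the rungs weight $k-1$. Then $D=2k$, and the rail is a spanning tree of weight $2k+1$. A path that replaces a rung consists of $k$ rail edges, or uses the added edge $st$, or uses another rung and at least one more edge. Its length is therefore at least $k>(1+\eps)(k-1)$. The weighting is $(\frac1{2k},\frac{k-1}2)$-good, and Lemma~\ref{lm:recursion} gives $\Omega(\eps^{-2})$.

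\paragraph{Weaves.}
Let $j$ be the largest integer with $2^{j(j+1)}\le1/(2\eps)$, so $j=\sqrt{\log(1/\eps)}-O(1)$. Let $k$ be the largest integer with $n=(2k)^j\le1/(2\eps)$. Then $k\ge2^j$, so $(1+1/k)^j\le2$ and $n\ge1/(4\eps)$. Put $N=k^j=n/2^j$, and consider any $(j,k)$-weave.

We assign numbers $g_i$ to the terms of its woven sequence, and lengths to the edges of $Y$, following the recursive definition. A $(0,k)$-woven sequence receives the number $0$. In a $(d,k)$-woven sequence, for each $0\le a<k$, add $ak^{d-1}$ to the numbers in its subsequences $2a+1$ and $2a+2$. Also add $k^{d-1}$ to the length of its separating edge. Relative to that sequence, the numbers lie in $[0,k^d-1]$, begin with $0$ and end with $k^d-1$. At the end, add $1/|E(Y)|$ to every length to make it positive. Then
\[
w(Y)=1+\sum_{d=1}^j(2k)^{j-d}k^{d-1}\le1+2^jk^{j-1}\le2N .
\]
We have $g_1=0$, $0\le g_i<N$ and $g_{i+1}\le g_i+1$. Moreover,
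\begin{equation}\label{eq:weave}
g_{i'}+d_Y(y_i,y_{i'})\ge g_i+1\qquad\text{for } i<i'.
\end{equation}
To see this, take the smallest sequence in the recursion that contains both terms, and say it is $(d,k)$-woven. If the terms lie in its subsequences $2a+1$ and $2a+2$, then $g_i-g_{i'}\le k^{d-1}-1$ and $d_Y(y_i,y_{i'})\ge k^{d-1}$. Otherwise $g_{i'}\ge g_i+1$.

Give the rail edges weight $1$, and give the rung $x_iy_i$ weight $w_i=n-i+g_i+N<2n$. The rail, the last rung and $Y$ form a spanning tree of weight at most $n+4N$. Every path from $x_0$ to $Y$ has length at least $n+N$. So $n+N\le D\le n+4N$, and (i) and (ii) hold with $\gamma=4N/n=2^{2-j}$ and $\mu=n/4$.

For (iii), note that $\eps w_i<1$. It suffices to show that every other path from $x_i$ to $y_i$ has length at least $w_i+1$. Such a path crosses between the rail and $Y$ an odd number of times.
\begin{itemize}[noitemsep]
\item If it crosses at least three times, its length is at least $(n-i+N)+2N\ge w_i+1$.
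\item If it crosses once, on a rung $i'>i$, apply \eqref{eq:weave}.
\item If it crosses once, on a rung $i'<i$, its length is at least $w_i+2(i-i')+g_{i'}-g_i\ge w_i+1$.
\item If it crosses once, on the added edge, its length is at least $i+n+N\ge w_i+1$, as $g_i<i$.
\end{itemize}
Lemma~\ref{lm:recursion} now gives lightness $\Omega(2^jn)=\Omega(\eps^{-1}2^{\sqrt{\log(1/\eps)}})$. This completes the proof of Theorem~\ref{thm:lower}.\qed

\section{The Framework: Proof of Theorem~\ref{thm:framework}}\label{sec:framework}

Let $S$ be the greedy spanner, scaled so that all weights are at least $1$. Fix a minimum spanning tree $\mst\subseteq S$, and call the other edges of $S$ \emph{chords}. Put $a=\lceil\log(2\cdot10^4/\eps)\rceil$. Split the chords into $a$ groups according to $\lfloor\log w(e)\rfloor\bmod a$. It suffices to show that each group weighs $O(\Gamma/\eps)\,w(\mst)$.

Fix a group. It consists of sets $E_1,E_2,\dots$, where the weights in $E_i$ lie in $[L_i,2L_i)$ and $L_{i+1}=2^aL_i$. Put
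\[
\tau_i=\eps L_i/2,\qquad\delta_i=\tau_i/100,\qquad\text{so that}\quad\delta_{i+1}\ge100L_i .
\]
Let $\tilde S$ be obtained from $S$ by subdividing the MST into edges of length at most $\delta_1$. The class $\mc$ excludes some $K_r$ with $r\ge4$, and so does $\tilde S$. Hence Lemma~\ref{lm:sparse} applies to all minors of $\tilde S$. Let $S_i$ consist of the subdivided MST and $E_1\cup\dots\cup E_{i-1}$. When the level $i$ is fixed we write $L,\tau,\delta$.

\subsection{Cluster Trees}

A \emph{cluster tree at level $i$} is a tree $T$ whose nodes are the parts of a partition of $V(\tilde S)$ into sets that are connected in $S_i$. Each edge of $T$ is a specified edge of $S_i$ between the two parts. Its midpoint is a \emph{door} of both nodes. The \emph{points} of a node are its vertices and its doors. Each node $C$ has a weight $\omega(C)\in[0,\delta]$, and we require:
\begin{itemize}[noitemsep]
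\item[(P1)] Any two points of $C$ are at distance at most $\delta$ in $S_i$.
\item[(P2)] Any two doors of $C$ are at distance at most $\omega(C)$ in $S_i$.
\end{itemize}
Give an edge $CC'$ of $T$ the length $(\omega(C)+\omega(C'))/2$, and let $d_T$ be the resulting distance. Passing from door to door shows that
\begin{equation}\label{eq:realize}
d_{S_i}(u,v)\le d_T(C,C')+2\delta\qquad\text{for points $u$ of $C$ and $v$ of $C'$.}
\end{equation}
From now on a chord means a member of $E_i$, and its \emph{ends} are the nodes that contain its endpoints. Lemma~\ref{lm:greedy} and \eqref{eq:realize} imply that distinct chords $e=xy$ and $e'=x'y'$ satisfy
\begin{align}
w(e)+\tau&\le d_T(x,y),\label{eq:one}\\
w(e)+\tau&\le w(e')+d_T(x,x')+d_T(y,y').\label{eq:two}
\end{align}

\begin{lemma}\label{lm:cells}
For $f\ge\tau/4$, a subtree of $T$ of weight $W$ can be partitioned into at most $1+4W/f$ subtrees, called \emph{cells}, of diameter at most $f$.
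\end{lemma}
\begin{proof}
Root the subtree. Repeatedly cut off the remaining subtree of a lowest node whose remaining subtree has height at least $f/4$. Each such cell weighs at least $f/4$ and has height at most $f/4+\delta\le f/2$. Whatever is left at the end forms one more cell.
\end{proof}

\begin{lemma}\label{lm:count}
If $q$ disjoint subtrees have total weight $W$, then $O(q+W/\tau)$ chords have both ends in their union.
\end{lemma}
\begin{proof}
Partition the subtrees into cells of diameter at most $\tau/4$ and contract the cells. By \eqref{eq:one} no chord becomes a loop. By \eqref{eq:two}, applied with $w(e)\ge w(e')$, no two chords become parallel. Apply Lemma~\ref{lm:sparse}(i).
\end{proof}

\subsection{Designing a Potential Function}

In case (a) of Theorem~\ref{thm:framework} we track no family of gadgets. In case (b) we track a $k$-ladder whose tower of some height $h$ is not in $\mc$. In case (c) we also track a family of $(j,\kappa)$-weaves over which no tower of some height $h'$ is in $\mc$.

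Let $C$ be a node, or the union of a subtree, that is left by exactly two edges of $T$. Let $\alpha,\alpha'$ be the endpoints of these edges outside $C$. We say that $C$ \emph{carries} a tower if $\tilde S[C]$ together with these two edges contains a model of the tower such that one terminal branch set contains $\alpha$, the other contains $\alpha'$, and every other branch set contains an original vertex. Every such $C$ carries the tower of height $0$.

Each node has a non-negative integer \emph{rank} for each tracked family. We require:
\begin{itemize}
\item[(P3)] A node with a positive rank has at most two doors. If it has exactly two doors, and has rank $p\ge1$ for a family, then it carries a tower of height $p-1$ over that family.
\end{itemize}
No set carries a ladder tower of height greater than $h$. Such a tower has a subtower of height $h$ avoiding both terminals, and by Observation~\ref{obs:subdiv} this subtower would belong to $\mc$. The same holds for weaves and $h'$. Positive ranks will be assigned only to nodes that have two doors at the time. So the sum $\rho(C)$ of the ranks of a node is always at most a constant $A\ge1$. Define
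\[
\Phi(T)=\sum_{C\in T}\omega(C)\Bigl(2-\frac{\rho(C)}A\Bigr).
\]
The factor in parentheses lies in $[1,2]$.

At level $1$, let $T$ be the subdivided MST, with singleton nodes of rank $0$. Let $\omega(v)$ be the minimum of $\delta_1$ and half the total length of the tree edges at $v$. Then (P1)--(P3) hold and $\Phi\le2w(\mst)$.

\begin{lemma}\label{lm:level}
Given a cluster tree at level $i$ satisfying (P1)--(P3), there is one at level $i+1$ whose potential is smaller by some $\Delta_i\ge0$, where $|E_i|=O(\Gamma\Delta_i/\tau_i)$.
\end{lemma}

The lemma gives $w(E_i)\le2L_i|E_i|=O(\Gamma\Delta_i/\eps)$. Since $\sum_i\Delta_i\le2w(\mst)$, Theorem~\ref{thm:framework} follows.

\subsection{Constructing the Next Level: Proof of Lemma~\ref{lm:level}}

If $E_i$ is empty we keep $T$. Otherwise, root $T$. The \emph{core} consists of the root and all nodes that have a descendant at distance at least $L$. The components of the rest of $T$ are \emph{twigs}. Let $B_0$ be their total weight, and let $\lambda$ be the number of core nodes without a child in the core. Each of these $\lambda$ nodes has twigs of total weight at least $L-\delta$ below it. (If the core is just the root, this follows from \eqref{eq:one}.) Hence $\lambda L=O(B_0)$.

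\paragraph{Links and hubs.}
Call a core node \emph{special} if it is the root or does not have exactly one child in the core. There are at most $2\lambda$ special nodes, and the other core nodes form at most $2\lambda$ paths. Cut each path into consecutive \emph{segments} of weight in $[20L,21L]$, leaving a remainder of weight less than $20L$. We regard the twigs attached to a segment as belonging to it.

Number the segments along each path. For some residue modulo $4$, at least half of the chords have no end in a segment with that residue. Call these segments \emph{links}. The components of $T$ that remain after deleting the links are \emph{hubs}. Each link joins two hubs, and the hubs and links form a tree. It suffices to count the chords with both ends in hubs.

A hub is \emph{regular} if it consists of the three segments between consecutive links of one path. Its core nodes then form its \emph{spine}, whose weight lies in $[60L,63L]$. Every other hub contains a special node. So there are at most $2\lambda$ irregular hubs, and their total weight is $O(\lambda L+B_0)=O(B_0)$.

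We describe three operations on $T$.

\paragraph{Pruning.}
Absorb each twig into the core node to which it is attached, keeping the weight and ranks of that node. The potential decreases by at least $B_0$. By Lemma~\ref{lm:count}, there are $O(B_0/\tau)$ chords inside irregular hubs.

\paragraph{Exchanging.}
Consider the multigraph on the hubs formed by the chords between different hubs, and let $F$ be a maximal forest in it. At most $2|F|$ hubs are incident to these chords. By Lemma~\ref{lm:count}, their number is $O((|F|L+B_0)/\tau)$.

Extend $F$ by links to a spanning tree on the hubs. Exactly $|F|$ links are unused. Absorb each unused link into the adjacent hub node at one end, without changing that node's weight or ranks, and drop the tree edge at its other end. Make the chords of $F$ edges of the cluster tree. Give their ends weight $3L$ and rank $0$. This weight suffices for (P2), since any two doors of such a node are within distance $2L+\delta$. The potential decreases by at least $(20L-2\cdot2\cdot3L)|F|=8L|F|$.

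\paragraph{Merging.}
Turn each regular hub $H$ into one node. Its weight is the distance in $S_{i+1}$ between its two doors. By (P2), this is at most the weight of the spine.

For each tracked family, let $p$ be the maximum of $1$ and the ranks on the spine. We call $p$ the \emph{base rank} of $H$. The hub carries a tower of height $p-1$: if $p>1$, take the model in a spine node of rank $p$ and extend its terminal branch sets along the spine. Give the new node rank $p+1$ if $H$ carries a tower of height $p$, and rank $p$ otherwise. Let $\Delta_H\ge0$ be the resulting decrease in potential. We prove the next lemma in Section~\ref{sec:hub}.

\begin{lemma}\label{lm:hub}
The number of chords with both ends in a regular hub $H$ is $O(\Gamma\Delta_H/\tau)$.
\end{lemma}

Each operation produces nodes whose weight is at most $100L\le\delta_{i+1}$ and whose points are pairwise within distance $100L$. So (P1) holds at level $i+1$, and (P2) holds by construction. Property (P3) also persists: a node of positive rank that loses a door has at most one left, and a node that gains a door receives rank $0$.

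The three counts together show that $|E_i|$ is $O(\Gamma/\tau)$ times the sum of the three decreases. Performing only the operation with the largest decrease proves Lemma~\ref{lm:level}.\qed

\section{Counting Chords in a Hub: Proof of Lemma~\ref{lm:hub}}\label{sec:hub}

Fix a regular hub $H$ that contains at least one chord, and draw its spine from left to right. Let $W$ be the weight of the spine and $B$ the weight of its twigs. Let $W-\sigma$ be the weight of the merged node. Then $\Delta_H\ge\sigma+B$. By Lemma~\ref{lm:count},
\begin{equation}\label{eq:trivial}
H\text{ contains }O((L+B)/\tau)\text{ chords.}
\end{equation}

The \emph{projection} of a node $v$ of $H$ is $v$ itself if $v$ is on the spine, and otherwise the spine node to which its twig is attached. Let $\pi(v)$ be the distance from the leftmost spine node to the projection of $v$. Let $\off(v)\le B+\delta$ be the distance from $v$ to its projection. For a chord $e=xy$ with $\pi(x)\le\pi(y)$, put
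\[
\gain(e)=\pi(y)-\pi(x)-w(e).
\]
Then
\[
\tau-\off(x)-\off(y)\ \le\ \gain(e)\ \le\ \sigma+\off(x)+\off(y)+4\delta .
\]
The first inequality follows from \eqref{eq:one}. The second follows from \eqref{eq:realize} by routing from the left door of $H$ to its right door through $e$. Consequently $\tau\le\sigma+4B+8\delta$, and
\begin{equation}\label{eq:gain}
\sigma+B\ge\tau/5,\qquad|\gain(e)|\le3(\sigma+B).
\end{equation}
Thus $L+B=O(\Delta_H/\eps)$, and \eqref{eq:trivial} proves case (a).

We turn to cases (b) and (c). If the merged node exceeds its base rank for some family, then $\Delta_H\ge B+W/A$, and \eqref{eq:trivial} suffices. So we assume:
\begin{itemize}
\item[($*$)] For each tracked family, $H$ carries no tower whose height is the base rank.
\end{itemize}
Call a spine node \emph{deep} if each of its ranks equals the corresponding base rank. By (P3), a deep node has no twigs. Let $\eta$ be $\sigma$ plus the total weight of the nodes of $H$ that are not deep. Merging raises the rank sum of every other spine node, so $\Delta_H\ge\eta/A$. We will show that $H$ has $O(\Gamma\eta/\tau)$ chords. By \eqref{eq:trivial} and \eqref{eq:gain}, we may assume that $\tau/5\le\eta<L/100$.

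\paragraph{Assembling towers.}
All uses of ($*$) rest on the following construction. Deleting $z$ deep nodes, no two of them adjacent, cuts $H$ into consecutive parts $U_0,\dots,U_z$. Add to $U_0$ and $U_z$ the outer endpoints of the two tree edges leaving $H$. By (P3), each deleted node joins two consecutive parts by a tower whose height is one less than the base rank. The parts thus form a rail path whose edges have already been replaced by towers. If we can supply the remaining vertices and edges of a gadget, we contradict ($*$). Endpoints of chords are original vertices, so every branch set containing one meets the condition in the definition of carrying.

\subsection{Reduction to a Single Block}

A \emph{block} is a single deep node, or a component of $H$ with all deep nodes deleted. Each block contains an interval of the spine, so the blocks are ordered from left to right. Of two consecutive blocks, at least one is a deep node. Let $b(Y)=0$ if the block $Y$ is a deep node, and $b(Y)=\omega(Y)$ otherwise. Then $Y$ has diameter at most $b(Y)$, and $\sum_Yb(Y)\le\eta$.

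Call $Y$ \emph{small} if $b(Y)\le\tau/10$. There are at most $10\eta/\tau$ other blocks. By Lemma~\ref{lm:count}, only $O(\eta/\tau)$ chords have no end in a small block. By left--right symmetry, it suffices to count the chords $e=xy$ whose left end $x$ lies in a small block. Call the blocks of $x$ and $y$ the \emph{source} and the \emph{target} of $e$.

By \eqref{eq:gain}, $\pi(y)-\pi(x)>0.9L$. Split the chords into $O(1)$ sets, in each of which $\pi(x)$ varies by at most $L/2$, and fix one of them. In this set, every source precedes every target. Define
\[
g(e)=\pi(x)+w(e)=\pi(y)-\gain(e).
\]
Let $e=xy$ and $e'=x'y'$ be distinct chords such that the source of $e$ equals or precedes that of $e'$. Since sources are small, $d_T(x,x')\le\pi(x')-\pi(x)+\tau/5$. So \eqref{eq:two} gives
\begin{equation}\label{eq:key}
g(e')\ge g(e)+\tau/2-d_T(y,y').
\end{equation}
For a non-empty set $Q$ of chords, its \emph{spread} is $\spr(Q)=\max_Qg-\min_Qg$.

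\begin{lemma}\label{lm:groups}
The chords can be partitioned into sets $P_1,P_2,\dots$, where all chords of $P_c$ have the same target $Y_c$, so that $\sum_c\bigl(\spr(P_c)+b(Y_c)+\tau\bigr)=O(\eta)$.
\end{lemma}
\begin{proof}
Sort the chords by source from left to right, breaking ties by target from right to left. Suppose that a subsequence of $3k+2$ chords has strictly increasing targets. Its sources then increase strictly as well. Select its chords numbered $3,6,\dots,3k$. There are at least two blocks, and hence a deep node, before, between and after the $2k$ blocks containing their ends. These $k$ chords are therefore the rungs of a $k$-ladder, contradicting ($*$).

Classify each chord by the length of the longest subsequence with strictly increasing targets that ends at it. This gives at most $3k+1$ subsequences with non-increasing targets. Divide one of them into sets $P_1,\dots,P_q$ according to their targets $Y_1,\dots,Y_q$, listed from right to left. For $e=xy\in P_c$ and $e'=x'y'\in P_{c+1}$ we have $d_T(y,y')\le\pi(y)-\pi(y')+b(Y_c)+b(Y_{c+1})$. So \eqref{eq:key} yields
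\[
\min_{P_c}\gain-\max_{P_{c+1}}\gain\ \ge\ \tau/2-b(Y_c)-b(Y_{c+1}).
\]
All gains lie in $[-3\eta,3\eta]$. Summing over $c$, we get
\[
(q-1)\tau/2+\sum_c\Bigl(\max_{P_c}\gain-\min_{P_c}\gain\Bigr)\le8\eta .
\]
Finally, $\spr(P_c)$ exceeds the range of the gains in $P_c$ by at most $b(Y_c)$, and $\tau\le5\eta$.
\end{proof}

Lemma~\ref{lm:hub} now follows by summing the next lemma over the sets $P_c$.

\begin{lemma}\label{lm:block}
Let $P$ be one of these sets, let $Y$ be its target, and put $N=\spr(P)+b(Y)+\tau$. Then $|P|=O(\Gamma N/\tau)$.
\end{lemma}

Note that $\omega(Y)\le N$ and $N/\tau=O(1/\eps)$. We begin by thinning $P$. Partition $Y$ into $O(N/\tau)$ cells of diameter at most $\tau/4$. Two chords with the same source cannot end in the same cell, because \eqref{eq:key} applies to them in both orders. By Lemma~\ref{lm:sparse}(i), $|P|$ is at most a constant times the number of sources and cells.

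Keep one chord from each of the third, sixth, ninth, \dots\ sources, and let $P'$ be the resulting sequence, in left-to-right order. Then $|P|=O(|P'|+N/\tau)$, and we may assume that $P'$ is non-empty. There is a deep node before the first source of $P'$ and between any two of its sources. We say that a set of chords \emph{meets} a cell if one of them ends in it.

\subsection{Few Cells Are Active at a Time}

The next argument is in the spirit of generalized Davenport--Schinzel sequences \cite{Klazar92}.

\begin{lemma}\label{lm:active}
Let $\nu=k^4+1$. For every partition of $Y$ into $q$ cells, the sequence $P'$ can be cut into $O(q)$ intervals, each of which meets at most $\nu$ cells.
\end{lemma}
\begin{proof}
Cut $P'$ greedily into maximal such intervals. All but the last meet exactly $\nu$ cells. For each interval, contract the blocks from its first source to its last into one vertex. Contract each cell as well. The chords then give a bipartite minor of $\tilde S$. By Lemma~\ref{lm:sparse}(ii), the intervals meet only $O(q)$ distinct sets of cells. So it suffices to show that no four intervals $I_1<I_2<I_3<I_4$ meet the same $\nu$ cells.

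Suppose that they do. Among these cells, let $Z$ be one with the fewest tree edges between it and the right end of the spine. The path from $Z$ to that end avoids the other $k^4$ cells. Each of $I_1,I_2,I_3$ orders those $k^4$ cells by first visit. Two applications of the Erd\H{o}s--Szekeres theorem give $k$ cells on which the three orders are pairwise equal or opposite. Two of the three orders therefore agree on these cells. Hence $I_1\cup I_2\cup I_3$ contains chords $e_1,\dots,e_{2k}$, in this order, such that $e_c$ and $e_{c+k}$ end in the same cell $Z_c$, and $Z,Z_1,\dots,Z_k$ are distinct. Let $e_{2k+1}\in I_4$ end in $Z$.

Choose a deep node before the source of $e_1$, and one between the sources of $e_c$ and $e_{c+1}$ for each $c\le2k$. These give the rail of a $k$-ladder. For $1\le c\le k$, add $Z_c$ to the branch set of $v_c$, to which it is joined by $e_c$. The chord $e_{c+k}$ then provides the rung $v_cv_{c+k}$. The branch set of $v_{2k+1}$ follows the spine from the last chosen deep node to the source of $e_{2k+1}$, crosses that chord, and continues through $Z$ to the right end of $H$. It avoids $Z_1,\dots,Z_k$. This contradicts ($*$).
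\end{proof}

\subsection{Excluding Ladder Towers: Case (b)}

Let $\beta\ge2$ be a parameter, and let $m\ge1$ be the least integer with $\beta^m\tau/4\ge N$. Put $f_\ell=\beta^{m-\ell}\tau/4$ for $0\le\ell\le m$. Then $m=O(1+\log(1/\eps)/\log\beta)$, and $f_\ell<N$ for $\ell\ge1$. Starting from the single cell $Y$, apply Lemma~\ref{lm:cells} repeatedly. This gives nested partitions of $Y$ into \emph{$\ell$-cells} of diameter at most $f_\ell$. For $\ell\ge1$, the number of $\ell$-cells is at most $1+8N/f_\ell=O(N/f_\ell)$.

An \emph{$\ell$-piece} is a non-empty interval of the subsequence of $P'$ that ends in one $\ell$-cell. If an $\ell$-piece $Q$ is cut into consecutive non-empty parts $Q_1,\dots,Q_z$, then \eqref{eq:key} gives $\min_{Q_{c+1}}g\ge\max_{Q_c}g-f_\ell$. Therefore
\begin{equation}\label{eq:spread}
\sum_c\spr(Q_c)\le\spr(Q)+zf_\ell .
\end{equation}

For each $\ell$ we construct a partition $\mathcal Q_\ell$ of $P'$ into $\ell$-pieces. Start with $\mathcal Q_0=\{P'\}$, and obtain $\mathcal Q_{\ell+1}$ from $\mathcal Q_\ell$ as follows.
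\begin{description}[noitemsep]
\item[Step 1.] Apply Lemma~\ref{lm:active} to the $(\ell+1)$-cells, and cut the pieces at the boundaries of the resulting intervals.
\item[Step 2.] Cut each part into $O(1)$ consecutive parts, as specified in Section~\ref{sec:weave}. This step is omitted in case (b).
\item[Step 3.] Split each part according to the $(\ell+1)$-cells in which its chords end. This gives at most $\nu$ pieces per part.
\end{description}
Each interval in Step 1 meets at most $\nu$ of the $\ell$-cells, and the pieces belonging to one $\ell$-cell are consecutive. So Step 1 produces at most $|\mathcal Q_\ell|+O(N/f_{\ell+1})$ parts. Thus
\[
|\mathcal Q_{\ell+1}|\le c_0\bigl(|\mathcal Q_\ell|+N/f_{\ell+1}\bigr)
\]
for a constant $c_0\ge1$ that does not depend on $\beta$. We always take $\beta\ge2c_0$. Induction then gives $|\mathcal Q_\ell|\le4c_0N/f_\ell$ for $\ell\ge1$.

There are at most $|\mathcal Q_{\ell+1}|$ parts after Step 2. Hence the terms $zf_\ell$ in \eqref{eq:spread}, summed over $Q\in\mathcal Q_\ell$, total $O(\beta N)$. Within an $m$-piece, \eqref{eq:key} shows that $g$ increases by at least $\tau/4$ from each chord to the next. Writing $\Sigma_\ell=\sum_{Q\in\mathcal Q_\ell}\spr(Q)$, we obtain
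\begin{equation}\label{eq:bottom}
|P'|\le|\mathcal Q_m|+4\Sigma_m/\tau=O\bigl((N+\Sigma_m)/\tau\bigr).
\end{equation}

Now $\Sigma_0\le N$ and $\Sigma_{\ell+1}\le\nu(\Sigma_\ell+O(\beta N))$, so $\Sigma_m=O(\nu^m\beta N)$. Choose $\beta=\max\{2c_0,2^{\sqrt{\log(1/\eps)}}\}$. Then $\nu^m\beta=2^{O(\sqrt{\log(1/\eps)})}$, and \eqref{eq:bottom} proves Lemma~\ref{lm:block} in case (b).

\subsection{Excluding Weave Towers: Case (c)}\label{sec:weave}

The argument above loses a factor $\nu$ at every scale. We show that without weave towers the total loss is polylogarithmic. For a non-empty subsequence $Q$ of $P'$, let $\dep(Q)$ be the largest $d$ such that the ends of $Q$ in $Y$ contain a $(d,\kappa)$-woven subsequence.

\begin{claim}\label{clm:depth}
$\dep(P')<j$.
\end{claim}
\begin{proof}
Otherwise there are chords $e_1,\dots,e_n$ whose ends form a $(j,\kappa)$-woven sequence in $Y$. Choose a deep node before the source of $e_1$ and one between each two consecutive sources. These give the rail $x_0\cdots x_n$, where we stop the branch set of $x_n$ at the source of $e_n$. The chords are the rungs and $Y$ is the tree. The second terminal is the rightmost spine node of $Y$, extended to the right end of $H$.

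A node of $Y$ without an original vertex is a path of subdivision vertices. It is the end of no chord, and it has degree at most two. Contract each maximal path of such nodes into an adjacent node of $Y$. This preserves every separation of the sequence by an edge. We obtain a tower carried by $H$, contradicting ($*$).
\end{proof}

The next claim specifies Step 2. We apply it to each part produced by Step 1, with $d$ equal to the depth of the $\ell$-piece containing that part.

\begin{claim}\label{clm:cut}
Let $U$ be a subsequence of depth at most $d$ that meets at most $\nu$ of the $(\ell+1)$-cells. Then $U$ can be cut into at most $4\kappa\nu^2$ consecutive parts such that, in each part, at most one cell receives a subsequence of depth $d$.
\end{claim}
\begin{proof}
Cut $U$ greedily into maximal parts with this property. By maximality, the union of two consecutive parts has two cells that both receive subsequences of depth $d$. If there were $4\kappa\nu^2$ parts, then the same pair of cells would occur for $2\kappa$ disjoint such unions. From each of these unions take a $(d,\kappa)$-woven sequence, alternating between the two cells. Two disjoint subtrees are separated by an edge of $Y$. So the concatenation is $(d+1,\kappa)$-woven, a contradiction.
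\end{proof}

Take $\beta=2c_0$, so that $m=O(\log(1/\eps))$. Define
\[
\Psi_\ell=\sum_{Q\in\mathcal Q_\ell}\spr(Q)\,(\nu m)^{\dep(Q)} .
\]
Let $U$ be a part produced by Step 2 from a piece of depth $d$. In Step 3 it yields at most one piece of depth $d$ and at most $\nu$ pieces of smaller depth. Their contribution to $\Psi_{\ell+1}$ is at most
\[
\spr(U)\bigl((\nu m)^d+\nu(\nu m)^{d-1}\bigr)=(1+1/m)\,\spr(U)\,(\nu m)^d .
\]
By \eqref{eq:spread} and Claim~\ref{clm:depth},
\[
\Psi_0\le N(\nu m)^{j-1},\qquad
\Psi_{\ell+1}\le(1+1/m)\bigl(\Psi_\ell+O(N)(\nu m)^{j-1}\bigr).
\]
Hence $\Sigma_m\le\Psi_m=O(Nm^j)$. By \eqref{eq:bottom}, Lemma~\ref{lm:block} holds with $\Gamma=\log^j(1/\eps)$. This completes the proof of Lemma~\ref{lm:hub}, and with it the proof of Theorem~\ref{thm:framework}.\qed

\end{document}
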